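\documentclass[12pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\out}{\mathrm{out}}

\begin{document}
\title{Asymptotic decomposition for self-gravitating equivariant wave maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract.} We prove soliton resolution along a set of times of density one for equivariant wave maps coupled to the Einstein equations in $2+1$ dimensions. There is no restriction on the size of the data, the equivariance class or the coupling constant. The solution splits into a chain of static solitons, each living in the conical geometry created by the smaller ones, and a radiation field (for global solutions) or a regular part (at a finite time). In particular the final Bondi mass is quantized. The decomposition holds for all times when the chain is monotone. This covers every solution if the target is the hyperbolic plane, or if it is the sphere and the coupling is strong. The difficulty is that the metric is unknown and changes by a definite amount across each soliton, so that there is no linear wave equation to compare with. We adapt the method of two virial identities of Jia and Kenig, which needs no such comparison.

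\section{Introduction}

This paper concerns the final state of equivariant wave maps which generate the geometry of the $2+1$ dimensional spacetime they live on. The coupled system is energy critical. When the target is the hyperbolic plane, it describes vacuum spacetimes of dimension $3+1$ with a translational symmetry \cite{Moncrief}. When the target is the sphere, it has static solutions at every scale, the cosmic strings of Comtet and Gibbons \cite{CG}, which we call {\it solitons}. In the absence of gravity, solitons are known to concentrate, either singly \cite{KST,RR} or in towers \cite{HK,KP}.

According to the {\it soliton resolution conjecture}, nothing else can happen: once the radiation or the regular part is removed, only rescaled solitons should be left. For equivariant wave maps on Minkowski space this is now a theorem. Struwe \cite{Struwe} found a soliton in every singularity. A decomposition along a sequence of times was obtained in \cite{CKLS,Cote} for the co-rotational class, using the channels of energy of \cite{DKM}, and by Jia and Kenig \cite{JK} for higher classes. The result for all times is due to Duyckaerts, Kenig, Martel and Merle \cite{DKMM} in the co-rotational case and to Jendrej and Lawrie \cite{JL} in general.

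Much less is known when gravity is present. Andersson, Gudapati and Szeftel \cite{AGS} proved that the energy does not concentrate, and that solutions stay regular, for targets satisfying the Grillakis condition. That condition excludes solitons. Dodson and Gudapati \cite{DG} studied scattering for simplified versions of the system. To our knowledge there has been no description of large solutions at late times for the full system, and no decomposition for any target that carries solitons.

The obstacle is easy to state. Channels of energy, Strichartz estimates and profile decompositions all refer to a fixed linear equation. Here the energy only bounds the coefficients of the metric, and does not control their oscillation in time. Each soliton creates a deficit angle, which changes the equation seen by all the larger ones. The solitons in a chain are therefore not even rescalings of one profile.

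We follow the idea of \cite{JK}, which is to use two virial identities at the same times. In the notation introduced below, they will show that the averages in time of
\begin{equation}\label{eq:KH}
K(t)=\int_0^{\tau(t)/2}\Pi^2\,rdr,\qquad
H(t)=\int_0^{\tau(t)/2}c\left(f'(\phi)\Phi^2+\frac{f(\phi)^2}{\mu^2r^2}\right)rdr
\end{equation}
tend to zero. Where $K$ is small, the limits at all scales are static. The functional $H$ has no sign, but it vanishes on solitons and is coercive between them, so it removes the remaining energy. Three facts allow this scheme to survive the coupling to gravity. The gravitational terms in the first identity cancel exactly. With the local speed of light $c$ as a weight, $H$ vanishes on every soliton, whatever the ambient deficit angle. Finally, the energy flux makes the flow of light rays bi-Lipschitz, so the region away from the axis can be treated by transport along these rays. We also sharpen the choice of times in \cite{JK}, and obtain a set of density one in place of a sequence.

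\medskip
We now state the results. Let the target be a surface of revolution with metric $d\rho^2+h(\rho)^2d\vartheta^2$, let the map be $(\rho,\vartheta)=(\phi(t,r),k\theta)$, and put $g=kh$, $f=gg'$. We assume:
\begin{enumerate}
\item[(A1)] $G(\rho):=\int_0^\rho|g|\to\pm\infty$ as $\rho\to\pm\infty$;
\item[(A2)] $g\in C^\infty(\mathbb R)$, $g(0)=0$, and $g'\neq0$ on $\V:=\{g=0\}$.
\end{enumerate}
The main examples are $g=k\sin\rho$ and $g=k\sinh\rho$. Write the spacetime metric as
\[
\mu^{-2}(-c^2dt^2+dr^2)+r^2d\theta^2,
\]
and set
\[
\Pi=\frac{\phi_t}{c},\qquad \Phi=\phi_r,\qquad \Gamma=\frac{g(\phi)}{\mu r},\qquad
\bu=(\Pi,\Phi,\Gamma),\qquad e=\tfrac12|\bu|^2 .
\]
With coupling constant $\kappa>0$, the Einstein--wave map system is (see \cite{AGS})
\begin{align}
&\Pi_t=\frac1r(rc\Phi)_r-\frac{cf(\phi)}{\mu^2r^2},\label{eq:wave}\\
&\mu_r=-\kappa\mu re,\qquad \mu_t=-\kappa\mu rc\,\Pi\Phi,\qquad c_r=-\kappa cr\Gamma^2.\label{eq:einstein}
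\end{align}
By a {\it solution on $[0,T)$}, $T\le\infty$, we mean smooth functions $\phi$, $\mu>0$, $c>0$ on $[0,T)\times[0,\infty)$ which satisfy \eqref{eq:wave}, \eqref{eq:einstein} and
\[
\phi=0,\ \mu=1\ \text{ on } r=0,\qquad \phi=\ell_\infty\in\V,\ c=1\ \text{ for } r\ge R_0+t .
\]
The last condition says that the data are compactly supported and that time is measured at infinity. Let
\[
\E(t;r_1,r_2)=\int_{r_1}^{r_2}e\,rdr,\qquad E=\E(t;0,\infty).
\]
This is Thorne's C-energy \cite{Thorne}, and $E$ is conserved. The mass inside the radius $r$ is $(1-\mu)/\kappa$.

Let $\ell^-,\ell^+$ be neighbouring points of $\V$, in either order, let $m=|G(\ell^+)-G(\ell^-)|$, and let $\mu^->\kappa m$. The {\it soliton} from $\ell^-$ to $\ell^+$, with mass $m$ and inner value $\mu^-$, is the monotone solution of
\begin{equation}\label{eq:soliton}
r|Q'|=\frac{|g(Q)|}{\mu_Q},\qquad \mu_Q=\mu^--\kappa|G(Q)-G(\ell^-)|,
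\end{equation}
with $Q(0)=\ell^-$, $Q(\infty)=\ell^+$ and $Q(1)=(\ell^-+\ell^+)/2$. For $\lambda>0$ we write
\[
\bQ^{\lambda}(r)=\frac1\lambda\Big(0,\,Q',\,\frac{g(Q)}{r\mu_Q}\Big)\Big(\frac r\lambda\Big).
\]
A {\it chain} is a list of solitons $Q_1,\dots,Q_J$, $J\ge0$, in which $Q_j$ goes from $\ell_{j-1}$ to $\ell_j$, has mass $m_j$ and has inner value $1-\kappa\sum_{i<j}m_i$, and $\ell_0=0$. A chain is determined by the points $\ell_j$, and it satisfies
\begin{equation}\label{eq:bound}
\kappa(m_1+\dots+m_J)<1 .
\end{equation}

Put $\tau(t)=t$ if $T=\infty$ and $\tau(t)=T-t$ otherwise, and let $I(t)=[t,t+\tau(t)/2]$. A set $\T$ has {\it density one} if $|I(t)\setminus\T|=o(\tau(t))$ as $t\to T$. Throughout, $L^2$ means $L^2(rdr)$ unless another measure is indicated.

\begin{theorem}\label{th:main}
Assume {\rm (A1), (A2)} and consider a solution on $[0,T)$. There is a set $\T$ of density one with the following property. Every sequence in $\T$ tending to $T$ has a subsequence $t_n$ for which there are a chain $Q_1,\dots,Q_J$ and scales $\lambda_{1n}\ll\dots\ll\lambda_{Jn}\ll\tau(t_n)$ such that
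\begin{equation}\label{eq:decomp}
\begin{aligned}
\bu(t_n)&=\sum_{j=1}^J\bQ_j^{\lambda_{jn}}+\bu_{\out}(t_n)+o_{L^2}(1),\\
\phi(t_n)&=\sum_{j=1}^J\big(Q_j(\cdot/\lambda_{jn})-\ell_j\big)+\phi_{\out}+o_{L^\infty}(1).
\end{aligned}
\end{equation}
The outer terms do not depend on the sequence, and are as follows.

{\rm (1) (Global case)} If $T=\infty$, there is $F\in L^2(\mathbb R,du)$ such that
\[
\bu_{\out}(t,r)=r^{-1/2}F(t-r)\,(1,-1,0),\qquad \phi_{\out}=\ell_\infty .
\]

{\rm (2) (Blow up case)} If $T<\infty$, then $\bu_{\out}\in L^2$ is independent of $t$, and $\phi_{\out}$ is continuous on $[0,\infty)$.

In both cases $\ell_J=\ell:=\phi_{\out}(0)$, and
\begin{equation}\label{eq:mass}
M:=\lim_{t\to T}\frac{1-\mu(t,\tau(t)/2)}{\kappa}=m_1+\dots+m_J .
\end{equation}
\end{theorem}

\noindent{\it Remark.} By \eqref{eq:einstein},
\[
\mu=\exp\Big(-\kappa\int_0^re\,rdr\Big),\qquad c=\exp\Big(\kappa\int_r^\infty\Gamma^2\,rdr\Big).
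\]
So \eqref{eq:decomp} also describes the metric, up to a uniformly small error. In the global case $M$ is the final Bondi mass (see \cite{ABS} for this notion in $2+1$ dimensions), and $1-\kappa M=\exp(-\kappa E+\kappa\int F^2du)$.

\begin{theorem}\label{th:all}
Suppose that one of the chains in Theorem \ref{th:main} is monotone, which is automatic if $J\le1$. Then there are functions $\lambda_1(t)\ll\dots\ll\lambda_J(t)\ll\tau(t)$ such that \eqref{eq:decomp} holds with this chain as $t\to T$ through all times.
\end{theorem}

The bound \eqref{eq:bound} has no counterpart without gravity. It gives the complete conjecture in the following cases.

\begin{corollary}\label{cor}
{\rm (i)} Let $g=k\sin\rho$ and $\kappa\ge1/(4k)$. Then every solution satisfies \eqref{eq:decomp} for all times, with at most one soliton.

{\rm (ii)} Let $\V=\{0\}$, or let $g=k\sin\rho$ and $\kappa\ge1/(2k)$. Then $\|\bu(t)-\bu_{\out}(t)\|_{L^2}\to0$ as $t\to T$. Thus no energy concentrates at a finite time, and a global solution radiates all of its mass.
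\end{corollary}

\noindent{\it Remark.} Part (ii) includes the hyperbolic plane, and hence gives the late time behaviour of the corresponding vacuum spacetimes for large data. Two questions are not settled here. The first is whether \eqref{eq:decomp} holds for all times when the chain is not monotone. The second is regularity. The proof in \cite{AGS} has two steps, non-concentration and regularity at small energy. Part (ii) supplies the first step without the Grillakis condition, but we do not treat the second. In particular we do not claim that $J\ge1$ when $T$ is finite and maximal.

\medskip
Section 2 treats the region $r\gtrsim\tau(t)$. Section 3 contains the virial identities and the proofs of the theorems. The lemma which selects the times is proved in Section 4. The Appendix collects the local identities, the facts on light rays, and the convergence to static solutions. No result from the works cited above is needed in the proofs.

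\section{Asymptotics away from the axis}

Constants $C$ depend only on $g,\kappa,E$, unless a subscript indicates otherwise. Let $c_1=e^{2\kappa E}$. From \eqref{eq:einstein} and $\mu re\ge\mu r|\Phi\Gamma|=|\partial_rG(\phi)|$ we have
\begin{equation}\label{eq:basic}
\begin{gathered}
e^{-\kappa E}\le\mu\le1,\qquad 1\le c\le c_1,\\
\int_{r_1}^{r_2}|\partial_rG(\phi)|\,dr\le\frac{\mu(t,r_1)-\mu(t,r_2)}{\kappa}\le\E(t;r_1,r_2).
\end{gathered}
\end{equation}
By (A1) and (A2), $G$ is a homeomorphism of $\mathbb R$. Hence $|\phi|\le C$, and $g$ and its derivatives are bounded on the range of $\phi$. We use the variables
\[
a=\sqrt r\,(\Pi+\Phi),\qquad b=\sqrt r\,(\Pi-\Phi),\qquad \gamma=\sqrt r\,\Gamma,
\]
\[
\A=r(e+\Pi\Phi)=\tfrac12(a^2+\gamma^2),\qquad \B=r(e-\Pi\Phi)=\tfrac12(b^2+\gamma^2).
\]
An {\it outgoing} or {\it incoming ray} is a curve $r=X(t)$ with $X'=c(t,X)$ or $X'=-c(t,X)$ respectively. Their properties are listed in Lemma \ref{lm:rays}. The goal of this section is the following.

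\begin{proposition}\label{pr:outer}
There are $\bu_{\out}$ and $\phi_{\out}$ of the form stated in Theorem \ref{th:main}, with $\ell=\phi_{\out}(0)\in\V$, such that for every $\lambda\in(0,1/2]$
\begin{equation}\label{eq:outer}
\|\bu(t)-\bu_{\out}(t)\|_{L^2(r\ge\lambda\tau(t))}+\sup_{r\ge\lambda\tau(t)}|\phi(t,r)-\phi_{\out}(r)|\to0\quad\text{as } t\to T.
\end{equation}
\end{proposition}

In both cases $\|\bu_{\out}(t)\|_{L^2(r\le\tau(t)/2)}\to0$, and $\|\bu_{\out}(t)\|_{L^2}$ has a limit. So the proposition implies that the limit in \eqref{eq:mass} exists, and that for every $\lambda\in(0,1/2]$
\begin{equation}\label{eq:selfsim}
\E(t;\lambda\tau(t),\tau(t)/2)\to0,\qquad \sup_{\lambda\tau(t)\le r\le\tau(t)/2}|\phi(t,r)-\ell|\to0 .
\end{equation}

Estimates like \eqref{eq:selfsim} go back to Christodoulou and Tahvildar-Zadeh \cite{CTZ} and to Shatah and Tahvildar-Zadeh \cite{STZ}. At a finite time, the vanishing of the energy in this region was proved for the present system in \cite{AGS}. We use a version of their argument which serves both cases.

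\begin{lemma}\label{lm:gronwall}
Let $\rho$ be an outgoing ray on $(A,t_1]$, where $A\ge0$ and $\rho(A+)=0$. Let $0<\lambda\le1/2$, $\Lambda\ge1$ and $2A<h\le t_1/\Lambda$. Let $X$ be the outgoing ray through $(h,\lambda h)$, put $h'=\max(A,\lambda h/c_1)$, and define
\begin{gather*}
\eta_1=\int_{h'}^{\Lambda h}c\A(t,\rho(t))\,dt,\qquad \eta_2=\E(t_1;X(t_1),\rho(t_1)),\\
\eta_3=\sup_{h'<t\le h}g(\phi(t,\rho(t)))^2 .
\end{gather*}
Then $\E(h;\lambda h,\rho(h))\le C_\lambda(\eta_1+\eta_2+\eta_3+\Lambda^{-1})$.
\end{lemma}

\noindent{\it Proof.} We have $t-A\le\rho(t)\le c_1t$, so $\rho(h)>\lambda h$. Follow the incoming ray $Y$ through $(h,\lambda h)$ backward until it meets $\rho$, at a time $t'$. Since $\rho(t')\ge\lambda h$, we have $t'\ge h'$. For $\sigma\in[t',h]$ put
\[
y(\sigma)=\int_{t'}^{\sigma}c\B(s,Y(s))\,ds .
\]
By \eqref{eq:flux},
\begin{equation}\label{eq:triangle}
\E(\sigma;Y(\sigma),\rho(\sigma))=y(\sigma)+\int_{t'}^\sigma c\A(t,\rho(t))\,dt .
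\end{equation}
It is therefore enough to bound $y(h)$.

Let $X_\sigma$ be the outgoing ray through $(\sigma,Y(\sigma))$. Apply \eqref{eq:flux} between $X_\sigma$ and $\rho$, and use \eqref{eq:triangle}. This gives
\[
\int_\sigma^{\Lambda h}c\A(t,X_\sigma(t))\,dt\le y(\sigma)+\eta_1 .
\]
On $[\Lambda h,t_1]$ the same integral is at most $E$. Moreover $X_\sigma(t)\ge\lambda h+t-\sigma$, and this is at least $\lambda t$ for $t\ge h$. By \eqref{eq:transport} and the Cauchy--Schwarz inequality,
\[
b(\sigma,Y(\sigma))^2\le Cb(t_1,X_\sigma(t_1))^2+\frac{C_\lambda}{h}\big(y(\sigma)+\eta_1+\Lambda^{-1}\big).
\]
Along $Y$ the derivative of $\phi$ is $cb/\sqrt r$, and $r\ge\lambda h$. Hence $g(\phi)^2\le2\eta_3+C_\lambda y(\sigma)$ at $(\sigma,Y(\sigma))$, and so $\gamma^2\le C_\lambda h^{-1}(\eta_3+y(\sigma))$ there. Together these estimates give
\[
y'(\sigma)\le\frac{C_\lambda}{h}\big(y(\sigma)+\eta_1+\eta_3+\Lambda^{-1}\big)+Cb(t_1,X_\sigma(t_1))^2 .
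\]
By Lemma \ref{lm:rays}, the map $\sigma\mapsto X_\sigma(t_1)$ has derivative at most $-2/c_1$, and its image is $[X(t_1),\rho(t_1)]$. So the integral of the last term over $[t',h]$ is at most $C\eta_2$. Since $y(t')=0$ and $h-t'\le h$, Gronwall's inequality finishes the proof. \qed

\subsection{The blow up case}
Let $T<\infty$. The incoming rays which reach the axis at a time $s$ increase, as $s\uparrow T$, to an incoming ray $R(t)$ with $T-t\le R(t)\le c_1(T-t)$. We have $\int_0^Tc\B(t,R(t))\,dt\le E$. Along this ray,
\[
\Big|\frac d{dt}G(\phi)\Big|=c\mu|\gamma b|\le c\B,
\]
so $\phi(t,R(t))$ has a limit $\ell$. The integral of $\gamma^2\ge g(\phi)^2/R(t)$ along the ray is finite, so $\ell\in\V$.

The system is invariant under $t\mapsto T-t$, $\Pi\mapsto-\Pi$, and the support condition is not used in Lemma \ref{lm:gronwall}. We apply the lemma to the reversed solution, with $A=0$ and $t_1=T$. For fixed $\Lambda$, the quantities $\eta_1$ and $\eta_3$ tend to zero as $h\to0$ by the previous paragraph. So does $\eta_2$, because $\rho(t_1)-X(t_1)\le Ch$. Letting $\Lambda\to\infty$, we obtain
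\begin{equation}\label{eq:inside}
\E(t;\lambda\tau(t),R(t))\to0 .
\end{equation}

Next, let $t_0<t<T$ and $\delta>R(t)$. Apply \eqref{eq:flux} between $R$ and the incoming ray through $(t,\delta)$. This gives
\[
\E(t;R(t),\delta)\le\E(t_0;R(t_0),R(t_0)+c_1\delta)+\int_{t_0}^Tc\B(s,R(s))\,ds .
\]
Let $t\to T$, then $\delta\to0$, then $t_0\to T$. With \eqref{eq:inside} we get
\begin{equation}\label{eq:tight}
\lim_{\delta\to0}\limsup_{t\to T}\E(t;\lambda\tau(t),\delta)=0 .
\end{equation}

Now fix $\delta>0$ and put $t_\delta=\max(0,T-\delta/(2c_1))$. A ray through a point with $r\ge\delta$ and $t\ge t_\delta$ stays in $r\ge\delta/2$ on $[t_\delta,T)$. By \eqref{eq:transport}, $a$ and $b$ are bounded for $r\ge\delta$, $t\ge t_\delta$. Since $\delta$ is arbitrary, they are bounded on $[0,T)$ in every region $r\ge\delta$. In such a region $\phi_t$ and $\mu_t$ are then bounded, so $\phi$, $\mu$ and $\gamma$ converge uniformly as $t\to T$.

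By \eqref{eq:ab}, the derivative of $a$ along incoming rays is also bounded there. Take $s$ close to $T$, and $t,t'\in(s,T)$. At time $s$, the incoming rays through $(t,r)$ and $(t',r)$ are at distance at most $C|t-t'|$. As $a(s,\cdot)$ is uniformly continuous,
\[
\limsup_{t,t'\to T}\ \sup_{r\ge\delta}|a(t,r)-a(t',r)|\le C_{\delta}(T-s),
\]
where the constant may depend on the solution. Thus $a$ converges uniformly on $r\ge\delta$, and the same argument applies to $b$.

Call $\bu_{\out}$ and $\phi_{\out}$ the limits of $\bu$ and $\phi$ on $r>0$. Then $\bu_{\out}\in L^2$ by Fatou's lemma, and \eqref{eq:tight} gives the first convergence in \eqref{eq:outer}. By \eqref{eq:basic} and \eqref{eq:tight}, the oscillation of $\phi(t)$ on $[\lambda\tau(t),\delta]$ tends to zero as $t\to T$ and then $\delta\to0$. This interval contains $R(t)$. Hence $\phi_{\out}(0+)=\ell$, and the second convergence in \eqref{eq:outer} follows. \qed

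\subsection{The global case}
Let $T=\infty$. Fix $A>0$ and consider the region $r\ge t-A$ for large $t$. The solution is trivial for $r\ge t+R_0$, so the Cauchy--Schwarz inequality gives $|\phi-\ell_\infty|=O(t^{-1/2})$. Here the implicit constants depend on $A$ and on the solution. It follows that
\[
\gamma=O(t^{-1}),\qquad c_r=O(t^{-2}),\qquad c-1=O(t^{-2}).
\]
An incoming ray, followed backward from a point of the region, reaches $r\ge t+R_0$ within a bounded time. So $a=O(t^{-1})$ by \eqref{eq:transport}.

These bounds hold for every $A$. Along outgoing rays in the region, $t-r$ has derivative $O(t^{-2})$, and by \eqref{eq:ab} the derivative of $b$ is $O(t^{-2})(1+|b|)$. Thus $b$ is bounded, and it changes by $O(1/s)$ along such a ray after time $s$. If $t,t'>s$ and $u\le A$, the outgoing rays through $(t,t-u)$ and $(t',t'-u)$ are at distance $O(1/\min(t,t'))$ at time $s$. As in the previous subsection, $b(t,t-u)$ converges uniformly for $u\le A$. Call the limit $2F(u)$. This defines $F$ on $\mathbb R$, and $\int F^2du\le E$ by Fatou's lemma. We have shown that
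\begin{equation}\label{eq:wavezone}
\|\bu(t)-\bu_{\out}(t)\|_{L^2(r\ge t-A)}\to0\quad\text{for every } A .
\end{equation}

Let $\rho_A$ be the outgoing ray which leaves the axis at time $A$. By \eqref{eq:flux}, the limit $B(A)=\lim_{t\to\infty}\E(t;0,\rho_A(t))$ exists, and it is nonincreasing in $A$. Apply Lemma \ref{lm:gronwall} to $\rho_A$ and let $t_1\to\infty$. The ray $X$ lies outside $\rho_h$, so $\limsup\eta_2\le B(A)-B(\infty)$. As $h\to\infty$ we have $\eta_1\to0$, and also $\eta_3\to0$ because $\rho_A(t)\ge t-A$. Letting $\Lambda\to\infty$, we get
\begin{equation}\label{eq:bondi}
\limsup_{t\to\infty}\E(t;\lambda t,\rho_A(t))\le C_\lambda\big(B(A)-B(\infty)\big).
\end{equation}
The function $t-\rho_A(t)$ decreases to a finite limit $u_A$. By the convergence of $b$, the integral $\int_{u_A}^\infty F^2du$ is at most the left side of \eqref{eq:bondi}. This integral bounds $\frac12\|\bu_{\out}(t)\|^2_{L^2(r\le\rho_A(t))}$. So both $\bu$ and $\bu_{\out}$ are small on $[\lambda t,\rho_A(t)]$ when $A$ is large. With \eqref{eq:wavezone}, this proves the first convergence in \eqref{eq:outer}. In particular $\|\Gamma(t)\|_{L^2(r\ge\lambda t)}\to0$. The second convergence follows from $|\partial_rG(\phi)|\le r|\Phi\Gamma|$. \qed

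\section{Asymptotics near the axis}

Recall $K$ and $H$ from \eqref{eq:KH}. They are bounded and continuous for $t>0$.

\begin{lemma}\label{lm:virial}
As $t\to T$,
\[
\frac1{\tau(t)}\int_{I(t)}K(s)\,ds\to0,\qquad \frac1{\tau(t)}\int_{I(t)}H(s)\,ds\to0 .
\]
\end{lemma}

\noindent{\it Proof.} Fix $t$ and write $\tau=\tau(t)$. For $s\in I(t)$ we have $\tau/2\le\tau(s)\le3\tau/2$. Let $\chi(r)=\chi_0(r/\tau)$, where $0\le\chi_0\le1$ is smooth, equals $1$ on $[0,1/8]$ and vanishes on $[1/4,\infty)$. By \eqref{eq:selfsim}, $\E(s;\tau/8,\tau(s)/2)\to0$ uniformly for $s\in I(t)$. Note that $|f(\phi)|\le Cr|\Gamma|$. Multiplying \eqref{eq:v1} and \eqref{eq:v2} by $\chi$ and integrating in $r$, we find
\begin{align*}
\frac d{ds}\int\chi\,r^2\Pi\Phi\,dr&=-\int_0^{\tau(s)/2}c\,\Pi^2\,rdr+o(1),\\
\frac d{ds}\int\chi\,r\Pi f(\phi)\,dr&=-H(s)+O(K(s))+o(1),
\end{align*}
uniformly on $I(t)$. For every $\lambda\in(0,1/2]$, the two integrals on the left are bounded by
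\[
C\int_0^{\tau(s)/2}r\,e\,rdr\le C\tau\big(\lambda E+\E(s;\lambda\tau(s),\tau(s)/2)\big).
\]
By \eqref{eq:selfsim} they are $o(\tau)$. Integrate over $I(t)$. Since $c\ge1$, the first identity gives the claim for $K$, and the second then gives the claim for $H$. \qed

\medskip
Define the maximal function
\[
K^*(t)=\sup_{0<\sigma\le\tau(t)/2}\frac1\sigma\int_t^{t+\sigma}K(s)\,ds .
\]
By continuity, $K\le K^*$. When $K^*$ is small, the next proposition extracts the solitons and shows that $H$ controls the energy they leave behind.

\begin{proposition}\label{pr:bubbles}
Let $t_n\to T$ and $K^*(t_n)\to0$. After passing to a subsequence, there are points $0=\ell_0,\ell_1,\dots,\ell_J=\ell$ of $\V$, solitons $Q_j$ from $\ell_{j-1}$ to $\ell_j$, and scales $\lambda_{1n}\ll\dots\ll\lambda_{Jn}\ll\tau(t_n)$ with the following properties. For integers $L\ge2$, let
\[
\N_{n,L}=(0,\tau(t_n)/2]\setminus\bigcup_{j}[\lambda_{jn}/L,\,L\lambda_{jn}].
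\]

{\rm (a)} At the scale $\lambda_{jn}$ the solution converges to $Q_j$ in the sense of Lemma \ref{lm:limit}.

{\rm (b)} The limit $\nu=\lim\limits_{L\to\infty}\lim\limits_{n\to\infty}\int_{\N_{n,L}}e(t_n)\,rdr$ exists, and $\liminf H(t_n)\ge c_0\nu$, where $c_0>0$ depends only on $g,\kappa,E$.

{\rm (c)} If $\nu=0$, then $Q_1,\dots,Q_J$ is a chain, and \eqref{eq:decomp} and \eqref{eq:mass} hold.
\end{proposition}

\noindent{\it Proof.} {\it Step 1: the solitons.} Suppose that some scales have already been chosen, possibly none. Suppose that, along a subsequence, there are $r_n\le\tau(t_n)/2$ such that $|g(\phi(t_n,r_n))|$ is bounded below and the ratio of $r_n$ to each chosen scale tends to $0$ or $\infty$. Then $r_n\ll\tau(t_n)$ by \eqref{eq:selfsim}. Lemma \ref{lm:limit} gives a static limit $Q$ at the scale $r_n$, with $g(Q(1))\neq0$. By Lemma \ref{lm:static} it is a dilated soliton. We multiply $r_n$ by a constant to normalize it, and add it to the list of scales.

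By \eqref{eq:basic}, each soliton has energy at least equal to its mass. These masses are bounded below, since $\V$ has finitely many points in $[-C,C]$. So the process stops after finitely many steps, and we order the scales. This proves (a). As no further scale can be found,
\begin{equation}\label{eq:neck}
\lim_{L\to\infty}\limsup_{n\to\infty}\ \sup_{\N_{n,L}}|g(\phi(t_n))|=0 .
\end{equation}
Hence, on each component of $\N_{n,L}$, the function $\phi(t_n)$ stays close to a single point of $\V$. This point is $0$ on the first component, and it is $\ell$ on the last one by \eqref{eq:selfsim}. So the end points of the solitons match as stated. Together with (a) and \eqref{eq:outer}, this proves the second line of \eqref{eq:decomp}.

{\it Step 2: the second virial functional.} By a diagonal argument we may assume that the inner limit in (b) exists for each $L$. It is nonincreasing in $L$, so $\nu$ exists.

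Let $(Q,\bar\mu,\bar c)$ be the static limit at the scale $\lambda_{jn}$. By (a), the contribution of $[\lambda_{jn}/L,L\lambda_{jn}]$ to $H(t_n)$ is
\[
c(t_n,\lambda_{jn})\int_{1/L}^L\bar c\Big(f'(Q)Q'^2+\frac{f(Q)^2}{\bar\mu^2r^2}\Big)rdr+o(1).
\]
The factor in front is bounded. By the static form of \eqref{eq:v2}, the integral equals $[r\bar cQ'f(Q)]_{1/L}^L$. This tends to zero as $L\to\infty$, by \eqref{eq:soliton}.

At a point of $\V$ we have $f'=g'^2>0$. So \eqref{eq:neck} gives $c_0>0$ such that $f'(\phi)\ge c_0$ and $g'(\phi)^2\ge c_0$ on $\N_{n,L}$, for $L$ large and then $n$ large. Since $f^2/(\mu r)^2=g'^2\Gamma^2$ and $c\ge1$, the contribution of $\N_{n,L}$ to $H(t_n)$ is at least
\[
c_0\int_{\N_{n,L}}(\Phi^2+\Gamma^2)\,rdr\ge c_0\int_{\N_{n,L}}e\,rdr-c_0K(t_n).
\]
Letting $n\to\infty$ and then $L\to\infty$ proves (b).

{\it Step 3: the case $\nu=0$.} By \eqref{eq:basic}, the variation of $\mu(t_n)$ on $\N_{n,L}$ tends to zero as $n\to\infty$ and then $L\to\infty$. Across the $j$-th soliton, $\mu$ drops by $\kappa m_j$ in the same limit. Since $\mu=1$ on the axis, the inner value of $Q_j$ is $1-\kappa\sum_{i<j}m_i$, and \eqref{eq:mass} holds.

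It remains to prove the first line of \eqref{eq:decomp}. On $[\lambda_{jn}/L,L\lambda_{jn}]$ it follows from (a), because the other terms on its right side tend to zero there. On $\N_{n,L}$ every term is small when $L$ is large. On $r\ge\tau(t_n)/2$ it follows from \eqref{eq:outer}. \qed

\medskip
To apply (b) and (c) we need times at which $K^*$ and $H$ are both small. The next lemma provides them. Its proof is given in Section 4.

\begin{lemma}\label{lm:real}
Let $K\ge0$ and $H$ be bounded continuous functions on $(0,T)$ which satisfy the conclusion of Lemma \ref{lm:virial}. Assume that $\liminf H(t_n)\ge0$ whenever $t_n\to T$ and $K^*(t_n)\to0$. Then there is a set $\T$ of density one such that $K^*(t)+|H(t)|\to0$ as $t\to T$ in $\T$.
\end{lemma}

\noindent{\it Proof of Theorem \ref{th:main}.} Proposition \ref{pr:bubbles}(b), applied to an arbitrary subsequence, verifies the last hypothesis of Lemma \ref{lm:real}. Let $\T$ be the set given by that lemma. For a sequence in $\T$ tending to $T$, Proposition \ref{pr:bubbles} applies, and (b) gives $\nu=0$. The theorem follows from (c) and Proposition \ref{pr:outer}. \qed

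\medskip
\noindent{\it Proof of Theorem \ref{th:all}.} By hypothesis and \eqref{eq:mass}, $M=|G(\ell)|$. Choose $\sigma=\pm1$ with $\sigma\ell\ge0$. Completing the square in the first equation of \eqref{eq:einstein}, as in \cite{CG}, gives
\[
\frac{1-\mu(t,r_1)}\kappa-\sigma G(\phi(t,r_1))=\frac12\int_0^{r_1}\mu\big(\Pi^2+(\Phi-\sigma|\Gamma|)^2\big)\,rdr .
\]
For $r_1=\tau(t)/2$ the left side tends to zero. Hence $K(t)\to0$, and so $K^*(t)\to0$, through all times.

Thus Proposition \ref{pr:bubbles} applies to every sequence $t_n\to T$. The solitons it produces connect $0$ to $\ell$, so $\sum m_j\ge|G(\ell)|=M$. On the other hand, by (a), $M-\sum m_j$ is the limiting mass of $\N_{n,L}$, which is at least $e^{-\kappa E}\nu$. Therefore $\nu=0$ and the chain is monotone. There is only one monotone chain from $0$ to $\ell$.

For $t$ near $T$, let $\lambda_j(t)$ be the least $r$ with $\phi(t,r)=(\ell_{j-1}+\ell_j)/2$. The second line of \eqref{eq:decomp} and the strict monotonicity of $Q_j$ give $\lambda_j(t_n)/\lambda_{jn}\to1$. So every sequence tending to $T$ has a subsequence along which \eqref{eq:decomp} holds with the scales $\lambda_j(t_n)$. This is the assertion. \qed

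\medskip
\noindent{\it Proof of Corollary \ref{cor}.} If $\V=\{0\}$ there are no solitons. If $g=k\sin\rho$, every soliton has mass $2k$, and \eqref{eq:bound} reads $2k\kappa J<1$. Thus $J\le1$ in (i) and $J=0$ in (ii). Now apply Theorem \ref{th:all}. \qed

\section{The real analysis lemma}

Lemma \ref{lm:real} is a variant of the lemmas in \cite[Section 4]{JK}. There a sequence of times is found at which $K^*$ is small and $H$ is almost nonpositive. We use in addition that $H$ is almost nonnegative whenever $K^*$ is small. Its vanishing mean then forces it to be small at most times.

\medskip
\noindent{\it Proof of Lemma \ref{lm:real}.} Fix $s_0\in(0,T)$. Put $s_{n+1}=s_n+\tau(s_n)/2$ and $I_n=[s_n,s_{n+1}]$. Then $s_n\to T$, consecutive intervals have comparable lengths, and $I(t)\subset I_n\cup I_{n+1}$ for $t\in I_n$. Choose $\epsilon_n>0$ tending to zero such that
\[
\int_{I_n\cup I_{n+1}}K\,ds\le\epsilon_n^2|I_n|,
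\]
and let $\mathcal G_n=\{t\in I_n:\ K^*(t)\le\epsilon_n\}$. The weak type inequality of Hardy and Littlewood gives $|I_n\setminus\mathcal G_n|\le C\epsilon_n|I_n|$.

Let $H^-$ be the negative part of $H$. By the last hypothesis, $\sup_{\mathcal G_n}H^-\to0$. Since $H$ is bounded, $\int_{I_n}H^-=o(|I_n|)$. Hence
\[
\int_{I_n}|H|=\int_{I_n}H+2\int_{I_n}H^-\le\delta_n^2|I_n|
\]
for some $\delta_n>0$ tending to zero. Let
\[
\T=\bigcup_n\{t\in\mathcal G_n:\ |H(t)|\le\delta_n\}.
\]
By Chebyshev's inequality, $|I_n\setminus\T|\le(C\epsilon_n+\delta_n)|I_n|$. So $\T$ has density one, and $K^*+|H|\to0$ along it. \qed

\section{Appendix: Preliminaries on local identities, light rays and static solutions}

\subsection{Local identities and light rays}

\begin{lemma}
Solutions of \eqref{eq:wave}, \eqref{eq:einstein} satisfy
\begin{align}
\partial_t(re)&=\partial_r(rc\,\Pi\Phi),\label{eq:energy}\\
\partial_t(r^2\Pi\Phi)&=\partial_r\Big[\frac{r^2c}2(\Pi^2+\Phi^2-\Gamma^2)\Big]-rc\,\Pi^2,\label{eq:v1}\\
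\partial_t(r\Pi f)&=\partial_r(rc\,\Phi f)+rc\Big[f'(\Pi^2-\Phi^2)-\frac{f^2}{\mu^2r^2}\Big],\label{eq:v2}
\end{align}
where $f$ and $f'$ are evaluated at $\phi$. Moreover
\begin{equation}\label{eq:ab}
a_t-(ca)_r=-\frac cr\Big(\frac b2+\frac{g'\gamma}\mu\Big),\qquad
b_t+(cb)_r=\frac cr\Big(\frac a2-\frac{g'\gamma}\mu\Big).
\end{equation}
\end{lemma}

\noindent{\it Proof.} Identity \eqref{eq:energy} is the equality of the mixed derivatives of $\log\mu$. Identity \eqref{eq:v2} is \eqref{eq:wave} multiplied by $rf$. Adding and subtracting \eqref{eq:wave} and $\Phi_t=(c\Pi)_r$ gives \eqref{eq:ab}.

For \eqref{eq:v1}, start from
\[
\partial_t(r\Pi\Phi)=\Phi(rc\Phi)_r+r\Pi(c\Pi)_r-\frac{c\,(g(\phi)^2)_r}{2\mu^2r}.
\]
The first two terms on the right add up to
\[
\partial_r\Big[\frac{rc}2(\Pi^2+\Phi^2)\Big]+\frac c2(\Phi^2-\Pi^2)+\frac{rc_r}2(\Pi^2+\Phi^2).
\]
By \eqref{eq:einstein}, $(c\mu^{-2})_r=\kappa rc\mu^{-2}(\Pi^2+\Phi^2)$. So the third term, with its sign, equals
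\[
-\partial_r\Big[\frac{rc}2\Gamma^2\Big]-\frac c2\Gamma^2+\frac{\kappa r^2c}2\Gamma^2(\Pi^2+\Phi^2).
\]
Since $c_r=-\kappa cr\Gamma^2$, the last terms of these two displays cancel. Adding them and multiplying by $r$ gives \eqref{eq:v1}. \qed

\begin{lemma}\label{lm:rays}
Along a ray $r=X(t)$,
\begin{equation}\label{eq:flux}
\frac d{dt}\E(t;0,X(t))=\begin{cases}\ \ c\A&\text{if the ray is outgoing,}\\ -c\B&\text{if it is incoming.}\end{cases}
\end{equation}
In particular the integral of $c\A$ along an outgoing ray, and that of $c\B$ along an incoming ray, are at most $E$. The flow of either family of rays between two times has derivative in $[1/c_1,c_1]$. If $p,q$ lie on the same outgoing ray, in either order, then
\begin{equation}\label{eq:transport}
|b(p)|\le c_1|b(q)|+C\int\frac{\A^{1/2}}r\,dt,
\end{equation}
the integral being taken over the segment between them. On incoming rays the same holds with $a,\B$ in place of $b,\A$.
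\end{lemma}

\noindent{\it Proof.} Formula \eqref{eq:flux} follows from \eqref{eq:energy}. We have $|c_r|=\kappa c\gamma^2\le2\kappa c\min(\A,\B)$, so $\int|c_r|\,dt\le2\kappa E$ along any ray. The derivative of the outgoing flow is $j=\exp\int c_r\,dt$, which therefore lies in $[1/c_1,c_1]$. Along the ray, $(jb)'=j\,(b_t+(cb)_r)$, and \eqref{eq:ab} gives \eqref{eq:transport}. For incoming rays use $j=\exp(-\int c_r\,dt)$. \qed

\subsection{Static solutions}
By a {\it static solution} we mean a time independent solution $(Q,\bar\mu,\bar c)$ of \eqref{eq:wave}, \eqref{eq:einstein} on $r>0$, of finite energy, with $Q$ bounded and with $\bar\mu,\bar c$ between two positive constants. No condition is imposed on the axis, because smaller solitons may be hidden there. We write $\bar\Gamma=g(Q)/(\bar\mu r)$.

\begin{lemma}\label{lm:static}
For a static solution, either $Q$ is a constant in $\V$, or $Q$ is a dilation of a soliton and $\bar\mu=\mu_Q$.
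\end{lemma}

\noindent{\it Proof.} By \eqref{eq:v1}, $r^2\bar c\,(Q'^2-\bar\Gamma^2)$ is constant. The constant is zero because the energy is finite. So $Q'$ and $g(Q)$ vanish at the same points. If there is such a point, $Q$ is constant by uniqueness for the ordinary differential equation \eqref{eq:wave}. Otherwise $Q$ is strictly monotone and avoids $\V$. Its limits at $0$ and $\infty$ lie in $\V$, again because the energy is finite. Finally,
\[
\bar\mu'=-\kappa\bar\mu rQ'^2=-\kappa|G(Q)'|,
\]
which gives \eqref{eq:soliton}. \qed

\medskip
The last lemma adapts Struwe's convergence argument \cite{Struwe}, in the form given in the appendix of \cite{JK}. The new point is that the speed of light need not converge, since it depends on the field at larger scales. Only its shape does.

\begin{lemma}\label{lm:limit}
Let $t_n\to T$, $K^*(t_n)\to0$ and $\lambda_n\ll\tau(t_n)$. After passing to a subsequence, there is a static solution $(Q,\bar\mu,\bar c)$ such that
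\[
\phi(t_n,\lambda_nr)\to Q,\qquad \mu(t_n,\lambda_nr)\to\bar\mu,\qquad \frac{c(t_n,\lambda_nr)}{c(t_n,\lambda_n)}\to\bar c
\]
locally uniformly on $(0,\infty)$, and $\lambda_n\bu(t_n,\lambda_nr)\to(0,Q',\bar\Gamma)$ in $L^2_{\rm loc}(0,\infty)$.
\end{lemma}

\noindent{\it Proof.} Let $\phi_n(t,r)=\phi(t_n+\lambda_nt,\lambda_nr)$ for $0\le t\le1$, and define $\mu_n,c_n$ in the same way. These functions solve \eqref{eq:wave}, \eqref{eq:einstein} with the same energy. For each $L$ and large $n$,
\begin{equation}\label{eq:small}
\int_0^1\!\!\int_0^L\Pi_n^2\,rdrdt+\int_0^L\Pi_n(0,r)^2\,rdr\le2K^*(t_n)\to0 .
\end{equation}
The energy bound makes $\phi_n$ locally equicontinuous on $[0,1]\times(0,\infty)$. So a subsequence converges locally uniformly, and by \eqref{eq:small} the limit is a function $Q(r)$. For each $t$ we have $\Phi_n(t)\rightharpoonup Q'$ in $L^2_{\rm loc}$.

By Helly's theorem we may assume that the monotone functions $\mu_n(0,\cdot)$ converge pointwise, to $\bar\mu$. The equation for $\mu_t$ and \eqref{eq:small} show that $\mu_n(t,\cdot)\to\bar\mu$ in $L^1_{\rm loc}$, uniformly in $t$. By \eqref{eq:basic}, $\Gamma_n(t)\to\bar\Gamma$ in $L^2_{\rm loc}$, uniformly in $t$. The equation for $c_r$ then gives
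\[
c_n(t,r)=c_n(t,1)\big(\bar c(r)+o(1)\big),\qquad \bar c(r)=\exp\Big(-\kappa\int_1^r\bar\Gamma^2\,rdr\Big),
\]
locally uniformly. Here $1\le c_n(t,1)\le c_1$.

For $\zeta\in H^1$ with compact support in $(0,1)\times(0,\infty)$, equation \eqref{eq:wave} reads
\begin{equation}\label{eq:weak}
\iint\Big(r\Pi_n\zeta_t-rc_n\Phi_n\zeta_r-\frac{c_nf(\phi_n)}{\mu_n^2r}\,\zeta\Big)\,drdt=0 .
\end{equation}
Take $\zeta=\omega(\phi_n-Q)$, where $\omega\ge0$ is a smooth cutoff. By \eqref{eq:small} and the uniform convergence of $\phi_n$,
\[
\iint\omega rc_n\Phi_n(\Phi_n-Q')\,drdt\to0 .
\]
Also $\iint\omega rc_nQ'(\Phi_n-Q')\,drdt\to0$. This follows from the form of $c_n$, the weak convergence for each $t$, and dominated convergence. Subtracting, we see that $\Phi_n\to Q'$ in $L^2_{\rm loc}((0,1)\times(0,\infty))$.

Now take $\zeta=\omega_1(t)\omega_2(r)$ in \eqref{eq:weak}, with $\omega_1\ge0$ not identically zero. Divide by $\int\omega_1(t)c_n(t,1)\,dt$, which is bounded below, and let $n\to\infty$. This gives
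\[
(r\bar cQ')'=\frac{\bar cf(Q)}{\bar\mu^2r}.
\]
The strong convergence also lets us pass to the limit in the equation for $\mu_r$, so that
\[
(\log\bar\mu)'=-\tfrac\kappa2r(Q'^2+\bar\Gamma^2).
\]
In particular the monotone function $\bar\mu$ is continuous, and $\mu_n(0,\cdot)\to\bar\mu$ locally uniformly. By bootstrapping in these equations, $(Q,\bar\mu,\bar c)$ is smooth. It is a static solution by \eqref{eq:basic} and Fatou's lemma.

It remains to treat the time $t=0$. For $0<r_1<r_2$,
\[
\int_{r_1}^{r_2}e_n(0,r)\,rdr=\frac1\kappa\log\frac{\mu_n(0,r_1)}{\mu_n(0,r_2)}\to\frac12\int_{r_1}^{r_2}(Q'^2+\bar\Gamma^2)\,rdr .
\]
We already know that $\Pi_n(0)\to0$ and $\Gamma_n(0)\to\bar\Gamma$ in $L^2_{\rm loc}$. So the local norms of $\Phi_n(0)$ converge to those of $Q'$, and the weak convergence $\Phi_n(0)\rightharpoonup Q'$ is strong. \qed

\begin{thebibliography}{99}
\bibitem{AGS} L. Andersson, N. Gudapati, J. Szeftel, Global regularity for the 2+1 dimensional equivariant Einstein-wave map system, Ann. PDE 3 (2017).
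\bibitem{ABS} A. Ashtekar, J. Bi\v c\'ak, B. Schmidt, Asymptotic structure of symmetry-reduced general relativity, Phys. Rev. D 55 (1997).
\bibitem{CTZ} D. Christodoulou, A. S. Tahvildar-Zadeh, On the regularity of spherically symmetric wave maps, Comm. Pure Appl. Math. 46 (1993); On the asymptotic behavior of spherically symmetric wave maps, Duke Math. J. 71 (1993).
\bibitem{CG} A. Comtet, G. W. Gibbons, Bogomol'nyi bounds for cosmic strings, Nuclear Phys. B 299 (1988).
\bibitem{Cote} R. C\^ote, On the soliton resolution for equivariant wave maps to the sphere, Comm. Pure Appl. Math. 68 (2015).
\bibitem{CKLS} R. C\^ote, C. Kenig, A. Lawrie, W. Schlag, Characterization of large energy solutions of the equivariant wave map problem I, II, Amer. J. Math. 137 (2015).
\bibitem{DG} B. Dodson, N. Gudapati, On scattering for small data of 2+1 dimensional equivariant Einstein-wave map system, Ann. Henri Poincar\'e 18 (2017).
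\bibitem{DKMM} T. Duyckaerts, C. Kenig, Y. Martel, F. Merle, Soliton resolution for critical co-rotational wave maps and radial cubic wave equation, Comm. Math. Phys. 391 (2022).
\bibitem{DKM} T. Duyckaerts, C. Kenig, F. Merle, Classification of radial solutions of the focusing, energy-critical wave equation, Camb. J. Math. 1 (2013).
\bibitem{HK} S. Hwang, K. Kim, Construction of infinite time bubble tower solutions to critical wave maps equation, arXiv:2603.01793.
\bibitem{JL} J. Jendrej, A. Lawrie, Soliton resolution for energy-critical wave maps in the equivariant case, J. Amer. Math. Soc. 38 (2025).
\bibitem{JK} H. Jia, C. Kenig, Asymptotic decomposition for semilinear wave and equivariant wave map equations, Amer. J. Math. 139 (2017).
\bibitem{KP} J. Krieger, J. M. Palacios, Long finite time bubble trees for two co-rotational wave maps, arXiv:2602.22825.
\bibitem{KST} J. Krieger, W. Schlag, D. Tataru, Renormalization and blow up for charge one equivariant critical wave maps, Invent. Math. 171 (2008).
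\bibitem{Moncrief} V. Moncrief, Reduction of Einstein's equations for vacuum space-times with spacelike $U(1)$ isometry groups, Ann. Physics 167 (1986).
\bibitem{RR} P. Rapha\"el, I. Rodnianski, Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang--Mills problems, Publ. Math. IH\'ES 115 (2012).
\bibitem{STZ} J. Shatah, A. S. Tahvildar-Zadeh, Regularity of harmonic maps from the Minkowski space into rotationally symmetric manifolds, Comm. Pure Appl. Math. 45 (1992).
\bibitem{Struwe} M. Struwe, Equivariant wave maps in two space dimensions, Comm. Pure Appl. Math. 56 (2003).
\bibitem{Thorne} K. S. Thorne, Energy of infinitely long, cylindrically symmetric systems in general relativity, Phys. Rev. 138 (1965).
\end{thebibliography}
\end{document}
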